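\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,palatino,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pj}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Bn}{\{\pm1\}^n}
\newcommand{\ep}{\varepsilon}
\newcommand{\an}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Optimal mixing does not imply parallel sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a distribution on $\{\pm1\}^n$ satisfies $C$-approximate tensorization of entropy, then Glauber dynamics samples from it in $\widetilde O(Cn)$ sequential steps. We show that in general, parallelism saves only logarithmic factors. Any algorithm that evaluates the unnormalized probability mass function at $Q$ points needs $\Omega(Cn/\ln^4Q)$ adaptive rounds. This holds even when $C$ is arbitrarily close to $1$ and every conditional marginal is arbitrarily close to $1/2$. In particular, with polynomial work a single step of $k$-Glauber dynamics takes $\widetilde\Omega(k)$ rounds. We extend the bound to two further settings: (1) For every $A$ and $\beta>0$, algorithms making $n^A$ queries need $n^{1-\beta}$ rounds even if the distribution is also $O(A/\beta)$-spectrally independent under all pinnings and external fields. (2) For smooth densities on Euclidean space satisfying a log-Sobolev inequality with condition number $\kappa$, polynomially many queries need $\widetilde\Omega(\kappa)$ rounds, which matches parallel Langevin dynamics.
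\end{abstract}

\section{Introduction}

Markov chains are the standard tool for sampling from a distribution $\mu_H(x)\propto e^{H(x)}$ when one can evaluate the Hamiltonian $H$. On the hypercube $\Bn$, the basic chain is Glauber dynamics, which resamples one random coordinate at a time. For many distributions it is now known to mix in $O(n\ln n)$ steps, and the usual route to such a bound is approximate tensorization of entropy \cite{CMT15,CLV21,AJK22}. These steps are sequential. This paper asks whether the inequality that bounds their number also allows them to be taken in parallel.

There are reasons to expect so. In $\R^n$, a log-Sobolev inequality with bounded condition number gives a sampler that uses polylogarithmically many rounds of queries \cite{ACV24}. On product spaces, Lee \cite{Lee24} proved that under approximate tensorization, \emph{$k$-Glauber dynamics}, which resamples $k$ random coordinates at once, gains a factor $\Omega(k)$ in mixing. It then remains to implement one block update quickly. Lee did this for high-temperature Ising and $p$-spin models, obtaining parallel time $\widetilde O(\sqrt n)$, and proposed the method as a framework for other families. Faster algorithms for both models have followed \cite{CLYZ25,ADH26}. All of them use the particular form of $H$. For a general distribution one can enumerate the $2^k$ configurations of the block, which with polynomial work saves a factor of $\ln n$.

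We show that no algorithm saves more than a polylogarithmic factor in general.

\subsection{Main results}

An \emph{$(r,Q)$-sampler} is a randomized algorithm that makes at most $Q$ queries to $H$, in at most $r$ adaptive rounds, and then outputs a point. Its computation is otherwise unrestricted. We say that it \emph{fails} on $H$ if the law of its output is at total variation (TV) distance at least $0.99$ from $\mu_H$.

Let $\mathcal H_n(C,\ep)$ be the class of functions $H:\Bn\to\R$ such that
\begin{itemize}
\item $\mu_H$ satisfies $C$-approximate tensorization of entropy, and
\item flipping any one coordinate changes $H$ by at most $\ep$.
\end{itemize}
The second condition gives full support and puts every conditional marginal within $\ep/4$ of $1/2$. The uniform distribution has $C=1$ and $\ep=0$. See Section~\ref{s:prelim} for definitions.

\begin{thm}[Glauber dynamics is nearly optimal in parallel]\label{t:main}
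For every $\ep\in(0,1)$ there is $c>0$ such that the following holds. Let $C\ge1+\ep$ and $2\le Q\le e^{cn}$. If
\[
1\le r\le \frac{c\,Cn}{\ln^4Q},
\]
then every $(r,Q)$-sampler fails on some $H\in\mathcal H_n(C,\ep)$.
\end{thm}

Glauber dynamics itself samples from this class in $O(Cn\ln n)$ rounds of two queries each. So for any polynomial, or even quasi-polynomial, number of queries, the round complexity of the class is $\widetilde\Theta(Cn)$. The theorem also determines the cost of a block update up to logarithmic factors.

\begin{cor}\label{c:block}
Fix $\ep\in(0,1)$ and $A\ge1$. Suppose that for all $H\in\mathcal H_n(2,\ep)$ and all current states, an algorithm simulates a step of $k$-Glauber dynamics to TV error $n^{-2}$, using $t\ge1$ rounds and $n^A$ queries. Then $t=\Omega_{A,\ep}(k/\ln^5n)$.
\end{cor}

One might hope to recover a speedup from spectral independence \cite{ALO20}, which controls the correlations in every conditional distribution. The lower bound remains nearly linear under this assumption, even when it is imposed for all external fields.

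\begin{thm}\label{t:si}
Fix $\ep,\beta\in(0,1)$ and $A\ge1$. For all large $n$, every $(n^{1-\beta},n^A)$-sampler fails on some $H\in\mathcal H_n(1+\ep,\ep)$ for which $\mu_H$ is $O(A/\beta)$-spectrally independent under all external fields. The implied constant is universal.
\end{thm}

Thus there is no sampler for $\eta$-spectrally independent distributions that uses $f(\eta)n^{0.99}$ rounds and $f(\eta)n^{O(1)}$ queries, for any function $f$, even when Glauber dynamics mixes in $O(n\ln n)$ steps.

The construction also works in continuous space. A density $\rho\propto e^{-V}$ has \emph{condition number at most $\kappa$} if there are $L,\alpha>0$ with $L/\alpha\le\kappa$ such that $\|\nabla^2V\|\le L$ everywhere and the log-Sobolev inequality $\Ent_\rho[F^2]\le\frac2\alpha\E_\rho\|\nabla F\|^2$ holds.

\begin{thm}\label{t:cont}
Let $r\ge1$ and $Q\ge2$. There is a dimension $m=O(\ln Q)$ in which every $(r,Q)$-sampler fails on some smooth density $\rho\propto e^{-V}$ with condition number $O(r\ln^4Q)$. This holds even if a query returns $V$ and all of its derivatives. The standard Gaussian $\nu$ satisfies $\mathrm{KL}(\nu\|\rho)=O(\ln Q)$.
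\end{thm}

Hence $\Omega(\kappa/\ln^4Q)$ rounds are necessary. This matches the $\widetilde O(\kappa)$ rounds of \cite{ACV24} up to logarithmic factors.

The proofs have three steps. We first construct a random layered graph on which the random walk relaxes in about $M^2$ steps, and in which a parallel algorithm needs nearly as many rounds to reach a typical vertex (Section~\ref{s:maze}). We then turn the graph into a mixture of product measures on a space of small dimension, so that a density query reveals no more than a few graph queries (Section~\ref{s:mix}). Finally, we replace each coordinate by the parity of many bits (Section~\ref{s:cube}). This gives an algorithm no new information, but one sweep of Glauber dynamics now performs many sweeps of the small instance.

Our bounds concern oracle access, and they do not rule out fast algorithms for explicit families such as pairwise models. They leave two questions open. The spectral independence constant in Theorem~\ref{t:si} grows with $A$, so samplers making $n^{g(\eta)}$ queries for a suitable function $g$ are not excluded. Also, we prove approximate tensorization for $\mu_H$ itself, and we do not treat the smaller class in which it holds with the same constant under every pinning.

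\subsection{Related work}

\subsubsection{Parallel algorithms for discrete sampling}

Single-site chains can be simulated in parallel under Lipschitz or Dobrushin-type conditions \cite{FHY21,LY22}. In particular, Liu and Yin \cite{LY22} simulate a sweep in a number of rounds governed by the norm of the Dobrushin influence matrix. For the Ising model with interaction matrix of norm bounded below $1$, polylogarithmic depth is achieved in \cite{CLYZ25}. For the high-temperature $p$-spin model, \cite{ADH26} improves Lee's bound to $\widetilde O(n^{1/3})$. Theorem~\ref{t:main} shows that results of this kind need a hypothesis beyond optimal mixing and bounded marginals.

With an oracle for \emph{counting} the picture is different. Given all conditional marginals, any distribution can be sampled in $\widetilde O(\sqrt n)$ rounds \cite{ABC25}, and a lower bound of $\widetilde\Omega(n^{1/3})$ is proved in \cite{AGR24}. Given the log-Laplace transform, polylogarithmically many rounds suffice when all external fields yield bounded covariance \cite{AHL23,ACV24}. The distributions in Theorem~\ref{t:si} have this property, so they separate the two kinds of oracle almost as far as possible.

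\subsubsection{Lower bounds}

Teng \cite{Ten95} identified barriers to the parallel simulation of particular chains. Our bounds apply to every algorithm, whether or not it simulates a chain. Classical round lower bounds, such as those for finding a matroid basis \cite{KUW88} and for convex optimization \cite{Nem94}, hide a sequence of blocks or directions and give about $n^{1/3}$ rounds. Related constructions give lower bounds for log-concave sampling at exponentially small error \cite{ZWS25}, a logarithmic bound at constant error \cite{Dog26}, and polynomial bounds for diffusion sampling with approximate scores \cite{KW26}. Under a log-Sobolev inequality, Zhou and Suzuki \cite{ZS26} show that $\Omega(\kappa)$ queries are needed in total, whereas Theorem~\ref{t:cont} bounds the number of rounds when each round may contain many queries. We know of no earlier polynomial round lower bound for discrete distributions with full support and optimal mixing.

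\subsubsection{Techniques}

Several ingredients come from earlier work. Random vertex names, and the coupling of an exploration with a tree, are used as in the glued-trees lower bound \cite{CCD03}. Hiding a long path in the hypercube goes back to lower bounds for local search \cite{Ald83,Aar06}. Our entropy inequality for mixtures follows the decomposition method of \cite{MR02,GLR18}. We also use the standard list-decoding argument for random codes \cite{Eli91}, and composition with parities is a familiar device in query complexity.

\section{Preliminaries}\label{s:prelim}

\subsection{Functional inequalities}

For $f\ge0$, let $\Ent_\mu[f]=\E_\mu[f\ln f]-\E_\mu f\,\ln\E_\mu f$. For a random variable $Y$, let $\Ent_\mu[f\mid Y]$ denote the \emph{average} over $Y$ of the entropy of $f$ under $\mu(\cdot\mid Y)$. We write $x_{\sim i}$ for the coordinates other than $i$, and $x_{\sim I}$ for those outside a set $I$.

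\begin{df}
A distribution $\mu$ on a product space satisfies \textbf{$C$-approximate tensorization of entropy} if $\Ent_\mu[f]\le C\sum_i\Ent_\mu[f\mid x_{\sim i}]$ for all $f\ge0$.
\end{df}

\begin{df}
For $\mu$ on $\Bn$ and $h\in\R^n$, let $\mu^h(x)\propto\mu(x)e^{\an{h,x}}$. We say that $\mu$ is \textbf{$\eta$-spectrally independent under all external fields} if for all $h,a\in\R^n$,
\[
\Var_{\mu^h}\an{a,x}\le(1+\eta)\sum_{i=1}^na_i^2\Var_{\mu^h}(x_i).
\]
\end{df}

The inequality says that the eigenvalues of the influence matrix of $\mu^h$ are at most $\eta$. Sending coordinates of $h$ to $\pm\infty$ shows that it also holds under every pinning.

We use the following standard facts.

\begin{pr}\label{p:facts}
\leavevmode
\begin{enumerate}
\item $\Ent_\mu[f]=\Ent_\mu[f\mid Y]+\Ent_\mu[\E_\mu(f\mid Y)]$.
\item $\Ent_\mu[f\mid Y]$ is convex in $f$ and concave in $\mu$. It does not increase when we condition on more variables.
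\item (Holley--Stroock) Suppose $a\le d\mu'/d\mu\le a'$. Passing from $\mu$ to $\mu'$ multiplies variances and conditional entropies by factors in $[a,a']$. It therefore changes approximate tensorization and log-Sobolev constants by a factor of at most $a'/a$.
\item Product measures satisfy $1$-approximate tensorization over their factors. So a product satisfies any approximate tensorization or log-Sobolev inequality that all its factors satisfy.
\item $\Var_\mu(\sqrt f)\le\Ent_\mu[f]$.
\item If $\pi$ has finite support and smallest atom $\pi_*$, then $\Ent_\pi[G^2]\le(2+\ln(1/\pi_*))\Var_\pi(G)$.
\end{enumerate}
\end{pr}

\begin{proof}
Part 1 is the chain rule, and part 4 is classical \cite{CMT15,BGL14}. Parts 2 and 3 follow from $\Var(F)=\inf_b\E(F-b)^2$ and
\[
\Ent_\mu[f\mid Y]=\inf_{g>0}\E_\mu\Big[f\ln\frac f{g(Y)}-f+g(Y)\Big],
\]
whose integrand is nonnegative and jointly convex in $(f,g)$. For part 5, take $\E f=1$. Jensen's inequality gives $\E[f\ln f]\ge-2\ln\E\sqrt f\ge1-(\E\sqrt f)^2$. For part 6, combine Rothaus's inequality $\Ent[G^2]\le\Ent[(G-\E G)^2]+2\Var(G)$ \cite[Lemma 5.1.4]{BGL14} with $\Ent_\pi[g]\le\ln(1/\pi_*)\E_\pi g$.
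\end{proof}

\subsection{Additional notation}

The constants in $O(\cdot)$ and $\Omega(\cdot)$ are universal unless a subscript says otherwise. The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for matrices. Since empty rounds can be deleted, we always assume that an $(r,Q)$-sampler has $r\le Q$.

\section{A random walk that cannot be sped up}\label{s:maze}

The simplest sequential problem is to follow a hidden path of length $M$. This takes $M$ rounds. But a random walk needs about $M^2$ steps to cross the path, so this example would give only a $\sqrt n$ lower bound. To close the gap, we hide which direction is forward. The algorithm then has to diffuse just as the walk does.

\begin{df}
A \textbf{random maze} with parameters $(N,M,R)$ is the following multigraph. There are $N$ vertices at each \emph{height} $0,1,\dots,M$. Those at height $0$ form the \emph{floor}. Each vertex below height $M$ has two upward half-edges, and each vertex above the floor has two downward half-edges. For each $j<M$, the $2N$ upward half-edges at height $j$ are paired with the $2N$ downward half-edges at height $j+1$ by an independent uniform matching.

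The floor vertices have the names $1,\dots,N$. The other vertices receive distinct uniformly random names in $\{N+1,\dots,R\}$. A \textbf{maze query} is a name in $[R]$. The answer is the sorted list of names of the neighbors of that vertex, with multiplicity, or $\bot$ if no vertex has that name.
\end{df}

\begin{thm}\label{t:maze}
Let $r,S\ge1$ be integers, and set
\begin{equation}\label{e:mazepar}
N=10^5S^2,\qquad B=1+\big\lceil\sqrt{8r\ln N}\big\rceil,\qquad M=1000B,\qquad R=10^4SNM.
\end{equation}
An algorithm that makes at most $S$ maze queries in $r$ rounds queries a vertex of height at least $3B$ with probability at most $10^{-3}$.
\end{thm}

\begin{proof}
We may assume that the algorithm is deterministic. Call a vertex \emph{exposed} once its name has appeared in an answer or, for a floor vertex, in a query. To \emph{open} an exposed vertex is to answer the first query of its name.

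\medskip\noindent\textbf{The algorithm sees a forest.}
Reveal the maze only as it is needed. At the start of a round, mark the queried floor vertices as exposed. Next, test each queried non-floor name that has not appeared in an earlier round, and call it a \emph{guess} if it belongs to a vertex. Then open the queried exposed vertices, revealing the partners of their unmatched half-edges one at a time. Call it a \emph{collision} if a partner belongs to a vertex that is already exposed.

Before the first guess or collision, each query exposes at most three vertices. So at most $3S$ vertices are exposed, at most $3S$ pairs of half-edges are revealed, and at most $4S$ names appear. Given the past, the names of the unexposed non-floor vertices form a uniform injection into the non-floor names that have not appeared. There are at least $R/2$ such names, so a tested name is a guess with probability at most $2NM/R$. Similarly, the partner of a half-edge is uniform among at least $2N-3S\ge N$ candidates, of which at most $6S$ belong to exposed vertices. The probability of any guess or collision is therefore at most
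\begin{equation}\label{e:bad}
\frac{2SNM}R+\frac{18S^2}N\le4\cdot10^{-4}.
\end{equation}

Conditioned on not being a guess or a collision, each step follows the rules of this \emph{ideal game}. Every tested name is answered by $\bot$. A floor vertex that is queried before it has appeared in an answer becomes a root. Opening a vertex creates one child for each of its half-edges, except the one leading to its parent. Each child receives a uniformly random name that has not yet appeared, among floor or non-floor names according to its height. The real and ideal games can thus be coupled to agree except with probability \eqref{e:bad}.

The ideal game grows a forest. A child can only be opened in a later round than its parent, so the forest has depth at most $r$. Number its vertices in order of creation, with siblings ordered by name.

\medskip\noindent\textbf{Heights are hidden away from the floor.}
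Suppose the ideal game creates a vertex of height at least $3B$. This vertex has an ancestor of height $2B$, which has a descendant of height $3B$. So for some $i,j\le3S$ the following event $E_{ij}$ occurs: vertex $i$ has height $2B$, and vertex $j$ is its first-created descendant of height $B$ or $3B$.

A vertex of height between $2$ and $M-1$ is opened by the following rule. Draw three new non-floor names for its children. Then, independently, choose one of the three children uniformly to \emph{reverse} direction. The other two continue in the direction, up or down, in which the vertex was entered.

Fix $i$ and $j$. Define a modified game in which, unless vertex $i$ is a root, this rule is applied to vertex $i$ and all its descendants regardless of their heights. Heights may now be arbitrary integers. On $E_{ij}$, the ideal and modified games agree until vertex $j$ is created, because until then every opened vertex in the subtree of $i$ has height strictly between $B$ and $3B$. Hence $\Pj(E_{ij})$ is at most the probability that, in the modified game, $i$ is not a root and $j$ is a descendant of $i$ whose height differs from that of $i$ by $B$.

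In the modified game, the reversal choices in the subtree of $i$ affect neither the answers nor the shape and numbering of the forest. Condition on all the other randomness. This fixes the path from $i$ to $j$, if there is one, and its length $t\le r$. Let $s_0\in\{\pm1\}$ be the direction in which $i$ was entered, and let $s_1,\dots,s_t$ be the directions along the path. These form a Markov chain that keeps its value with probability $2/3$, so $\E[s_{l+1}\mid s_0,\dots,s_l]=s_l/3$. It follows that
\[
X_l=s_1+\dots+s_l+\tfrac12(s_l-s_0)
\]
is a martingale with $X_0=0$ and increments bounded by $2$. A height difference of $B$ forces $|X_t|\ge B-1$. By Azuma's inequality,
\[
\Pj(E_{ij})\le2\exp\Big(-\frac{(B-1)^2}{8r}\Big)\le\frac2N.
\]
Summing over $i,j\le3S$ gives at most $18S^2/N\le2\cdot10^{-4}$. Adding \eqref{e:bad} proves the theorem.
\end{proof}

\section{From mazes to mixtures of product measures}\label{s:mix}

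We now represent each vertex of a maze by a product measure, and each edge by a sequence of product measures that interpolates between its ends. The resulting mixture has full support, so an algorithm may query it anywhere. We need two things: queries far from the explored part of the maze must be uninformative, and these same regions must not trap the dynamics. The first is arranged by flattening each component where it is negligible. The second is arranged by joining every floor vertex to a common reference measure.

Throughout this section, $(\Omega_0,\nu_0)$ is a probability space with \emph{features} $u:\Omega_0\to[-1,1]^d$ satisfying
\begin{equation}\label{e:feat}
\E_{\nu_0}u=0,\qquad 0.4\,I\preceq\Cov_{\nu_0}(u)\preceq0.6\,I.
\end{equation}
Fix $0<\delta\le1/(20d)$ and integers $1\le r\le Q$. For a large universal constant $C_0$, set
\[
q=\Big\lceil\frac{C_0\ln(2Q/\delta)}{d\delta^2}\Big\rceil,\qquad m=qd,\qquad K=m\delta^2.
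\]
Then $C_0\ln(2Q/\delta)\le K\le C_0\ln(2Q/\delta)+1$. Define $N,B,M,R$ by \eqref{e:mazepar}, with $r+1$ rounds and $S=(Q+1)m$ queries. Since $\ln R=O(\ln(QK/\delta))$, we can choose $C_0$ so that
\begin{equation}\label{e:K}
K\ge10^4\ln(2R/\delta).
\end{equation}
In particular $\ln N\le K$, and so $M=O(\sqrt{rK})$.

\subsection{Exponential tilts and a code}

Let $\nu=\nu_0^{\otimes q}$. For $z\in\Omega_0^q$, let $u(z)\in[-1,1]^m$ be the concatenation of the features of its $q$ entries. For $\theta\in\R^m$, define
\[
\Lambda(\theta)=\ln\E_\nu e^{\an{\theta,u}},\qquad p_\theta(z)=e^{\an{\theta,u(z)}-\Lambda(\theta)},\qquad d\nu_\theta=p_\theta\,d\nu.
\]
Each $\nu_\theta$ is a product of $q$ measures on $\Omega_0$. If $\|\theta\|_\infty\le3\delta$, each factor has density in $[e^{-0.3},e^{0.3}]$ with respect to $\nu_0$. By \eqref{e:feat} and Proposition~\ref{p:facts}(3),
\begin{equation}\label{e:hess}
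\tfrac14I\preceq\nabla^2\Lambda(\theta)=\Cov_{\nu_\theta}(u)\preceq I\qquad\text{whenever }\|\theta\|_\infty\le3\delta.
\end{equation}
Also $\Lambda(0)=0$ and $\nabla\Lambda(0)=0$, so $\Lambda(\theta)\ge\|\theta\|^2/8$ on this cube.

\begin{lem}\label{l:code}
There are codewords $\omega_1,\dots,\omega_R\in\{\pm1\}^m$ such that
\begin{enumerate}
\item $\an{\omega_a,\omega_{a'}}\ge-m/2$ for all $a,a'$;
\item for every $y\in[-1,1]^m$, the list $\mathcal L(y)=\{a\in[R]:\an{\omega_a,y}\ge\delta m/64\}$ has fewer than $m$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the codewords independently and uniformly. By Hoeffding's inequality, part 1 fails with probability at most $R^2e^{-m/8}$. If part 2 fails, then there are $m$ distinct names $a_1,\dots,a_m$ and a point $y$ with $\an{\sum_i\omega_{a_i},y}\ge\delta m^2/64$. By linearity we may take $y\in\{\pm1\}^m$. For fixed names and fixed $y$, the left side is a sum of $m^2$ independent signs, so the event has probability at most $e^{-Km/8192}$. There are at most $(2R)^m$ choices. By \eqref{e:K} and $m\ge K$, both failure probabilities are less than $1/2$.
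\end{proof}

Fix such a code. It does not depend on the maze. For a vertex $v$, write $\omega_v$ for the codeword of its name.

\subsection{The mixture}

Fix a maze. Let $\ell=\lceil2\sqrt K\rceil$ and $T=(M+1)\ell$. Let $v_0,\dots,v_M$ be a random upward path, which starts at a uniform floor vertex and follows a uniform upward half-edge at each step. Define $\theta_0,\dots,\theta_T$ by
\[
\theta_0=0,\qquad\theta_{(j+1)\ell}=\delta\omega_{v_j}\quad(0\le j\le M),
\]
with linear interpolation in between. Then $\|\theta_t\|_\infty\le\delta$ and $\|\theta_{t+1}-\theta_t\|\le2\sqrt K/\ell\le1$. Let $\pi$ be the law of $\theta_t$ when $t$ is uniform in $\{0,\dots,T\}$ and independent of the path.

Each $v_j$ is uniform among the vertices of its height, and each edge of the path is uniform among the $2N$ edges at its level. So $N(T+1)\pi$ is the sum of the following point masses, where $s$ ranges over $\{1/\ell,\dots,(\ell-1)/\ell\}$:
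\begin{enumerate}
\item[(a)] mass $N$ at $0$, and mass $1$ at $s\delta\omega_v$ for each floor vertex $v$;
\item[(b)] mass $1$ at $\delta\omega_v$ for each vertex $v$;
\item[(c)] mass $1/2$ at $\delta((1-s)\omega_v+s\omega_{v'})$ for each edge $vv'$.
\end{enumerate}
Note that (b) and (c) refer neither to heights nor to the orientation of edges.

To flatten the components, fix a smooth convex function $\psi$ with $\psi(t)=0$ for $t\le-1$ and $\psi(t)=t$ for $t\ge1$. Then $0\le\psi'\le1$. Let $\tau=K/64-1$ and
\[
\widetilde p_\theta=\exp\big(\psi(\ln p_\theta+\tau)-\tau\big),\qquad\text{so that}\qquad p_\theta\le\widetilde p_\theta\le p_\theta+e^{1-\tau}.
\]
Define
\[
w=\int\widetilde p_\theta\,d\pi(\theta),\qquad\overline w=\int p_\theta\,d\pi(\theta),\qquad d\rho\propto w\,d\nu,\qquad d\overline\rho=\overline w\,d\nu.
\]
The hard distribution is $\rho$. It is close to the exact mixture $\overline\rho$ in a strong sense. Indeed, the atom at $0$ gives $\overline w\ge1/(T+1)$ everywhere. We have $2N(T+1)\le R\sqrt K$, so \eqref{e:K} implies $(T+1)e^{1-\tau}\le\delta$. Therefore
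\begin{equation}\label{e:close}
\frac1{T+1}\le\overline w\le w\le(1+\delta)\overline w.
\end{equation}

\subsection{Entropy decomposition}

\begin{lem}\label{l:ent}
For every maze and every bounded $f\ge0$,
\[
\Ent_{\overline\rho}[f]\le O(rK^3)\int\Ent_{\nu_\theta}[f]\,d\pi(\theta).
\]
\end{lem}

\begin{proof}
Let $\theta,\theta'$ be consecutive points of a path. Then $\|2\theta'-\theta\|_\infty\le3\delta$, so \eqref{e:hess} gives
\[
1+\chi^2(\nu_{\theta'}\|\nu_\theta)=\exp\big(\Lambda(2\theta'-\theta)-2\Lambda(\theta')+\Lambda(\theta)\big)\le e^{\|\theta'-\theta\|^2}\le e.
\]
Put $F=\sqrt f$. By Cauchy--Schwarz, $(\E_{\nu_{\theta'}}F-\E_{\nu_\theta}F)^2\le2\Var_{\nu_\theta}(F)$. Telescoping along the path from $\nu_{\theta_0}=\nu$, we get for every $t$
\[
(\E_{\nu_{\theta_t}}F-\E_\nu F)^2\le2T\sum_{t'=0}^{T}\Var_{\nu_{\theta_{t'}}}(F).
\]
Let $\mathcal I=\int\Ent_{\nu_\theta}[f]\,d\pi$. By Proposition~\ref{p:facts}(5), $\int\Var_{\nu_\theta}(F)\,d\pi\le\mathcal I$. Averaging the last display over $t$ and over the path therefore gives
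\[
\int\E_{\nu_\theta}(F-\E_\nu F)^2\,d\pi\le\big(1+2T(T+1)\big)\mathcal I.
\]
Let $G(\theta)=(\E_{\nu_\theta}f)^{1/2}$. The triangle inequality in $L^2(\nu_\theta)$ gives $(G(\theta)-\E_\nu F)^2\le\E_{\nu_\theta}(F-\E_\nu F)^2$. Hence $\Var_\pi(G)\le(1+2T(T+1))\mathcal I$.

The atoms of $\pi$ have mass at least $1/(R\sqrt K)$, and $2+\ln(R\sqrt K)\le K$ by \eqref{e:K}. Parts 1 and 6 of Proposition~\ref{p:facts} now give
\[
\Ent_{\overline\rho}[f]=\mathcal I+\Ent_\pi[G^2]\le3K(T+1)^2\,\mathcal I.
\]
Finally, $T^2=O(M^2K)=O(rK^2)$.
\end{proof}

\subsection{Simulating a density query}

\begin{lem}\label{l:hard}
For every $(r,Q)$-sampler with query access to $w$, there is a maze for which the law of its output is at TV distance at least $0.99$ from $\rho$. If $\Omega_0=\R$ and $u$ is smooth, this holds even if queries also return all derivatives of $w$.
\end{lem}

\begin{proof}
Let $\theta=\delta((1-s)\omega_a+s\omega_{a'})$ with $s\in[0,1]$, and suppose that neither $a$ nor $a'$ lies in $\mathcal L(u(z))$. By Lemma~\ref{l:code}(1),
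\[
\|\theta\|^2\ge K\big(1-3s(1-s)\big)\ge K/4,
\]
so $\Lambda(\theta)\ge K/32$. Since $\an{\theta,u(z)}<K/64$, we have $\ln p_\theta(z)<-K/64$. Thus
\begin{equation}\label{e:flat}
\widetilde p_\theta(z)=e^{-\tau}.
\end{equation}
In the smooth case, the strict inequality shows that \eqref{e:flat} holds in a neighborhood of $z$.

To answer a query at $z$, make the maze queries in $\mathcal L(u(z))$ simultaneously. There are fewer than $m$ of them. The point masses of type (a) are known in advance. The answers determine all those of types (b) and (c) that involve a vertex in the list. By \eqref{e:flat}, every remaining component has the value $e^{-\tau}$, and their total weight is one minus the weight already accounted for. So we can compute $w(z)$ exactly, and in the smooth case its derivatives too.

Let $\mathcal G$ be the set of $z$ for which $\mathcal L(u(z))$ contains the name of a vertex of height at least $3B$. Simulate the sampler, and in one extra round query the list of its output $\widehat z$. This uses at most $S$ maze queries in $r+1$ rounds. By Theorem~\ref{t:maze}, $\Pj(\widehat z\in\mathcal G)\le10^{-3}$ for a random maze, and hence for some fixed maze.

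On the other hand, if $t\ge(3B+1)\ell$, then $\theta_t$ involves only vertices of height at least $3B$. By \eqref{e:flat}, $\widetilde p_{\theta_t}=e^{-\tau}$ outside $\mathcal G$. The other values of $t$ make up a fraction at most $(3B+1)/(M+1)\le0.004$. Since $\E_\nu w\ge1$,
\[
\rho(\mathcal G^c)\le\int_{\mathcal G^c}w\,d\nu\le0.004+e^{1-\tau}\le0.005.
\]
The event $\mathcal G$ witnesses the claimed TV distance.
\end{proof}

\section{Lower bounds on the hypercube}\label{s:cube}

We prove one statement with a parameter $d$ that trades the number of rounds against spectral independence. Theorem~\ref{t:main} is the case $d=1$, and Theorem~\ref{t:si} takes $d$ to be a small multiple of $\ln n$.

\begin{thm}\label{t:general}
There is a universal constant $C_1$ such that the following holds. Let $\ep\in(0,1)$, let $d\ge1$ and $1\le r\le Q$ be integers, and put $\lambda=\ln(2Qd/\ep)$. If $n\ge C_1\ep^{-2}5^d\lambda$, then every $(r,Q)$-sampler fails on some
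\[
H\in\mathcal H_n\Big(1+\frac\ep5+\frac{C_15^d\lambda^4r}{\ep^2n},\ \ep\Big)
\]
for which $\mu_H$ is $C_1(1+\lambda/d)$-spectrally independent under all external fields.
\end{thm}

We choose the features in Section~\ref{s:feat} and improve the tensorization constant in Section~\ref{s:parity}. We bound the correlations in Section~\ref{s:corr}, and combine the pieces in Section~\ref{s:proofs}.

\subsection{Features at many scales}\label{s:feat}

If the features were individual bits, pinning could leave one free bit for each of them, and the mixture would correlate all $m$ of these bits. We instead use $d$ oscillating functions of one sum, with geometrically spaced frequencies. Under any external field, the sum fluctuates at a single scale. Slower features barely move at that scale, and faster ones average out, so only a bounded number correlate with linear functions.

Let $D=4^{d+2}$, let $\nu_0$ be uniform on $\Omega_0=\{\pm1\}^D$, and define
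\begin{equation}\label{e:sines}
u_j(\xi)=\sin\Big(\alpha_j\sum_{i=1}^D\xi_i\Big),\qquad\alpha_j=2^{-j},\qquad1\le j\le d.
\end{equation}

\begin{lem}\label{l:sines}
The features \eqref{e:sines} have the following properties.
\begin{enumerate}
\item They satisfy \eqref{e:feat}.
\item Flipping one bit changes $u$ by at most $2$ in $\ell_1$-norm.
\item Under any product measure on $\{\pm1\}^D$, every affine function $L$ satisfies
\[
\sum_{j=1}^d|\Cov(L,u_j)|\le6\sqrt{\Var(L)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The features are odd, so they have mean zero under $\nu_0$. Moreover,
\[
\E_{\nu_0}[u_ju_l]=\tfrac12\big(\cos^D(\alpha_j-\alpha_l)-\cos^D(\alpha_j+\alpha_l)\big).
\]
We have $0\le\cos\alpha\le e^{-\alpha^2/2}$ for $|\alpha|\le1$, and $|\alpha_j-\alpha_l|\ge|j-l|2^{-d}$. So the diagonal entries are within $e^{-32}$ of $1/2$, and the off-diagonal entries have absolute value at most $\frac12e^{-8(j-l)^2}$. Gershgorin's theorem gives part 1. Part 2 follows from $\sum_j2\alpha_j\le2$.

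For part 3, let $\xi_i$ have mean $t_i$ and variance $v_i=1-t_i^2$, and put $v=\sum_iv_i$. Write $\mathrm i=\sqrt{-1}$. Since $e^{\mathrm i\alpha\xi_l}=\cos\alpha+\mathrm i\xi_l\sin\alpha$,
\[
\E\Big[(\xi_i-t_i)e^{\mathrm i\alpha\sum_l\xi_l}\Big]=\mathrm iv_i\sin\alpha\prod_{l\ne i}(\cos\alpha+\mathrm it_l\sin\alpha).
\]
For $0<\alpha\le1/2$, the $l$th factor has squared modulus $1-v_l\sin^2\alpha\le e^{-v_l\alpha^2/2}$. Taking imaginary parts,
\[
|\Cov(\xi_i,u_j)|\le e^{1/16}v_i\alpha_je^{-v\alpha_j^2/4}.
\]
If $L$ has coefficients $a_i$, then $\sum_i|a_i|v_i\le\sqrt{v\Var(L)}$. With $y_j=\alpha_j\sqrt v$, we obtain
\[
|\Cov(L,u_j)|\le e^{1/16}\sqrt{\Var(L)}\;y_je^{-y_j^2/4}.
\]
Now $ye^{-y^2/4}\le\min\{y,1.5/y\}$, and the $y_j$ form a geometric sequence with ratio $1/2$. The terms $y_je^{-y_j^2/4}$ with $y_j\le1$ sum to at most $2$, and the others to at most $3$. Since $5e^{1/16}<6$, part 3 follows.
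\end{proof}

\subsection{Parities speed up Glauber dynamics}\label{s:parity}

Let $I_1,\dots,I_{n_0}$ be a partition of $[n]$. Define $z:\Bn\to\{\pm1\}^{n_0}$ by $z_a(x)=\prod_{i\in I_a}x_i$.

\begin{lem}\label{l:parity}
Let $\rho\propto w$ be a distribution on $\{\pm1\}^{n_0}$ that satisfies $C'$-approximate tensorization of entropy. Suppose that flipping a coordinate changes $\ln w$ by at most $\zeta$, and that $|I_a|\ge b\ge1$ for all $a$. Then $\mu(x)\propto w(z(x))$ satisfies $(e^\zeta+C'/b)$-approximate tensorization of entropy.
\end{lem}

\begin{proof}
Under $\mu$, the vector $z$ has law $\rho$, and the blocks $x_{I_a}$ are independent given $z$. Let $g(z)=\E_\mu(f\mid z)$, so that $\Ent_\mu[f]=\Ent_\mu[f\mid z]+\Ent_\rho[g]$.

For the first term, parts 4, 2 and 3 of Proposition~\ref{p:facts} give, in this order,
\[
\Ent_\mu[f\mid z]\le\sum_a\Ent_\mu[f\mid z,x_{\sim I_a}]\le\sum_a\Ent_\mu[f\mid x_{\sim I_a}]\le e^\zeta\sum_{i=1}^n\Ent_\mu[f\mid x_{\sim i}].
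\]
The last step uses that the law of $x_{I_a}$ given $x_{\sim I_a}$ has a density with respect to the uniform measure taking at most two values, whose ratio is at most $e^\zeta$.

For the second term, fix $a$ and $i\in I_a$. Delete one coordinate from each block, choosing $i$ in $I_a$, and let $x'$ denote the remaining coordinates. The map $x\mapsto(z,x')$ is a bijection, and under $\mu$ the vector $x'$ is uniform and independent of $z$. In these variables $g(z)=\E_{x'}f(z,x')$. Conditioning on $(z_{\sim a},x')$ is the same as conditioning on $x_{\sim i}$. By convexity,
\[
\Ent_\rho[g\mid z_{\sim a}]\le\E_{x'}\Ent_\rho[f(\cdot,x')\mid z_{\sim a}]=\Ent_\mu[f\mid x_{\sim i}].
\]
This holds for every $i\in I_a$. Averaging over $i\in I_a$ and summing over $a$,
\[
\Ent_\rho[g]\le C'\sum_a\Ent_\rho[g\mid z_{\sim a}]\le\frac{C'}b\sum_{i=1}^n\Ent_\mu[f\mid x_{\sim i}].\qedhere
\]
\end{proof}

\subsection{Spectral independence}\label{s:corr}

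Apply Section~\ref{s:mix} with the features \eqref{e:sines} and $\delta\le1/(20d^2)$. This gives a function $w$ on $\{\pm1\}^{n_0}$, where $n_0=qD$. For a partition of $[n]$ into $n_0$ nonempty blocks, set
\[
H(x)=\ln w(z(x)).
\]
By Lemma~\ref{l:sines}(2), flipping one coordinate of $z$ changes each $\ln p_\theta$ in the mixture by at most $2\delta$. Because $\psi$ is $1$-Lipschitz, the same is true of $\ln\widetilde p_\theta$, and hence of $\ln w$. So
\begin{equation}\label{e:lip}
\text{flipping one coordinate changes $\ln w$, and also $H$, by at most $2\delta$.}
\end{equation}

\begin{lem}\label{l:si}
For every maze, $\mu_H$ is $(1+75K/d)$-spectrally independent under all external fields.
\end{lem}

\begin{proof}
Fix $h,a\in\R^n$. Let $\gamma(x)\propto e^{\an{h,x}}$, and let $L(x)=\sum_ia_i(x_i-\E_\gamma x_i)$. We have $\mu_H^h\propto w(z(x))\gamma(x)$. By \eqref{e:close}, this distribution is pointwise at most $1+\delta$ times the distribution proportional to $\overline w(z(x))\gamma(x)$. The latter is a mixture of the distributions
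\[
\gamma_\theta(x)\propto e^{\an{\theta,u(z(x))}}\gamma(x),\qquad\|\theta\|_\infty\le\delta.
\]
The mixing weights depend on $h$, but we will not need them:
\begin{equation}\label{e:worst}
\Var_{\mu_H^h}(L)\le(1+\delta)\max_{\|\theta\|_\infty\le\delta}\E_{\gamma_\theta}L^2.
\end{equation}

Split $[n]$ into $q$ groups, one for each copy of $\Omega_0$. The $j$th group consists of the $D$ blocks whose parities form the $j$th entry $\xi^{(j)}\in\Omega_0$ of $z$. Write $L=\sum_jL_j$ and $\an{\theta,u(z)}=\sum_j\phi_j$ accordingly, and put $\sigma_j^2=\E_\gamma L_j^2$. The groups are independent under $\gamma_\theta$, and $|\phi_j|\le\delta d\le1/20$.

Under $\gamma$, the coordinates of $\xi^{(j)}$ are independent. The function $\E_\gamma(L_j\mid\xi^{(j)})$ is a sum of functions of single signs, so it is affine in $\xi^{(j)}$. It has variance at most $\sigma_j^2$, and it has the same covariance with $\phi_j$ as $L_j$ does. Lemma~\ref{l:sines}(3) therefore gives $|\E_\gamma[L_j\phi_j]|\le6\delta\sigma_j$. Also $|e^{\phi_j}-1-\phi_j|\le\phi_j^2\le\delta^2d^2\le\delta$. As $\E_\gamma L_j=0$,
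\[
|\E_{\gamma_\theta}L_j|=\frac{|\E_\gamma[L_je^{\phi_j}]|}{\E_\gamma e^{\phi_j}}\le7e^{1/20}\delta\sigma_j\le8\delta\sigma_j.
\]
Moreover, $\Var_{\gamma_\theta}(L_j)\le e^{1/10}\sigma_j^2$. By independence and Cauchy--Schwarz,
\[
\E_{\gamma_\theta}L^2=\sum_j\Var_{\gamma_\theta}(L_j)+\Big(\sum_j\E_{\gamma_\theta}L_j\Big)^2\le\big(e^{1/10}+64q\delta^2\big)\sum_{i=1}^na_i^2\Var_\gamma(x_i).
\]
Here $q\delta^2=K/d$.

Finally, by \eqref{e:lip}, the log-odds of $x_i$ under $\mu_H^h$ and under $\gamma$ differ by at most $2\delta$. The logarithm of the variance of a sign is a $1$-Lipschitz function of its log-odds, so $\Var_\gamma(x_i)\le e^{2\delta}\Var_{\mu_H^h}(x_i)$. Combining this with \eqref{e:worst} proves the lemma, because $(1+\delta)e^{2\delta}(e^{1/10}+64K/d)\le2+75K/d$.
\end{proof}

\subsection{Proofs of the discrete lower bounds}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:general}]
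Take $\delta=\ep/(20d^2)$ in the construction above. Then $K=O(\lambda)$, and
\[
n_0=qD=\frac{4^{d+2}K}{d\delta^2}=O(\ep^{-2}d^34^d\lambda)=O(\ep^{-2}5^d\lambda).
\]
For $C_1$ large we have $n\ge n_0$. Partition $[n]$ into $n_0$ blocks of size at least $b=\lfloor n/n_0\rfloor\ge n/(2n_0)$. The bound on the increments of $H$ is \eqref{e:lip}, and spectral independence is Lemma~\ref{l:si}.

\medskip\noindent\textbf{Entropy tensorizes.}
For $\|\theta\|_\infty\le\delta$, each of the $q$ factors of $\nu_\theta$ has a density on $\{\pm1\}^D$ whose values differ by a factor of at most $e^{2\delta d}\le2$. By parts 3 and 4 of Proposition~\ref{p:facts}, $\nu_\theta$ satisfies $2$-approximate tensorization over its $n_0$ bits. Lemma~\ref{l:ent} and concavity in the measure give
\[
\Ent_{\overline\rho}[f]\le O(rK^3)\sum_{a=1}^{n_0}\int\Ent_{\nu_\theta}[f\mid z_{\sim a}]\,d\pi\le O(rK^3)\sum_{a=1}^{n_0}\Ent_{\overline\rho}[f\mid z_{\sim a}].
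\]
By \eqref{e:close}, $\rho$ also satisfies $O(rK^3)$-approximate tensorization. Lemma~\ref{l:parity} then shows that $\mu_H$ satisfies it with constant
\[
e^{2\delta}+O\Big(\frac{rK^3n_0}n\Big)\le1+\frac\ep5+O\Big(\frac{5^d\lambda^4r}{\ep^2n}\Big).
\]

\noindent\textbf{The sampler fails.}
A query to $H$ can be answered with one query to $w$. Applying the map $z$ to the output therefore turns the given sampler into an $(r,Q)$-sampler for $\rho$. Choose the maze given by Lemma~\ref{l:hard}. The map $z$ sends $\mu_H$ to $\rho$ and cannot increase TV distance, so the original sampler fails on $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $d=1$ in Theorem~\ref{t:general}, so that $\lambda=O_\ep(\ln Q)$. For small $c$, the condition $\ln Q\le cn$ gives the required lower bound on $n$. The tensorization constant is at most $1+\ep/5+O_\ep(c)\,C$. Since $C\ge1+\ep$, we have $C-1-\ep/5\ge0.4\,\ep C$. So this constant is at most $C$ when $c$ is small enough.
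\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:block}]
By \cite[Theorem 1.1]{Lee24}, under $C$-approximate tensorization a step of $k$-Glauber dynamics contracts the KL-divergence from $\mu_H$ by a factor $1-\Omega(k/(Cn))$. For $H\in\mathcal H_n(2,\ep)$, every point mass has KL-divergence at most $2n$ from $\mu_H$. So $O((n/k)\ln n)$ simulated steps give a sample with TV error $o(1)$. This uses $O(t(n/k)\ln n)$ rounds and $n^{O(A)}$ queries. By Theorem~\ref{t:main}, the number of rounds must be $\Omega_{A,\ep}(n/\ln^4n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:si}]
Apply Theorem~\ref{t:general} with $Q=\lfloor n^A\rfloor$, $r=\lfloor n^{1-\beta}\rfloor$ and $d=\lfloor\frac\beta2\log_5n\rfloor$. For large $n$ we have $\lambda=O(A\ln n)$ and $5^d\le n^{\beta/2}$, so the hypothesis on $n$ holds. The tensorization constant is $1+\ep/5+O(\ep^{-2}\lambda^4n^{-\beta/2})\le1+\ep$. The spectral independence constant is $O(1+\lambda/d)=O(A/\beta)$.
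\end{proof}

\section{Lower bound for continuous sampling}

In Euclidean space the parities are not needed, because the time scale of the maze appears directly in the condition number.

\begin{proof}[Proof of Theorem~\ref{t:cont}]
Apply Section~\ref{s:mix} with $\Omega_0=\R$, $\nu_0=N(0,1)$, $d=1$, $u(z)=\sin z$ and $\delta=1/20$. The feature has mean zero and variance $(1-e^{-2})/2\in[0.4,0.6]$, so \eqref{e:feat} holds. Both $m$ and $K$ are $O(\ln Q)$. The target is $\rho\propto e^{-V}$ on $\R^m$, where
\[
V(z)=\tfrac12\|z\|^2-\ln w(z).
\]
By Lemma~\ref{l:hard}, the sampler fails for some maze. By \eqref{e:close}, $\mathrm{KL}(\nu\|\rho)\le\ln((1+\delta)(T+1))=O(\ln Q)$. It remains to bound the condition number.

The standard Gaussian satisfies $\Ent[F^2]\le2\E\|\nabla F\|^2$ \cite{BGL14}. For $\|\theta\|_\infty\le\delta$, parts 3 and 4 of Proposition~\ref{p:facts} give the same inequality for $\nu_\theta$, with $2e^{2\delta}$ in place of $2$. Lemma~\ref{l:ent} and \eqref{e:close} then give
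\[
\Ent_\rho[F^2]\le O(rK^3)\,\E_\rho\|\nabla F\|^2
\]
for all smooth bounded $F$.

Next, $\|\nabla\ln p_\theta\|^2\le K$ and $\|\nabla^2\ln p_\theta\|\le\delta$. So $g_\theta=\ln\widetilde p_\theta$ satisfies $\|\nabla g_\theta\|^2\le K$ and $\|\nabla^2g_\theta\|\le\delta+K\sup\psi''$. Differentiating $\ln w=\ln\int e^{g_\theta}\,d\pi$ twice gives
\[
\nabla^2\ln w(z)=\E[\nabla^2g_\theta(z)]+\Cov(\nabla g_\theta(z)),
\]
where $\theta$ is drawn with probability proportional to $e^{g_\theta(z)}\pi(\theta)$. Hence $\|\nabla^2V\|=O(K)$. The condition number is $O(rK^4)=O(r\ln^4Q)$.
\end{proof}

\end{document}
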